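\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\gE}{g_{\mathrm E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\Gb}{\overline{\Gamma_k}}
\newcommand{\loc}{\mathrm{loc}}

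\begin{document}
\title[Green functions for the $\sigma_k$-Yamabe problem]{Green Function Asymptotics, Positivity and Pole Regularity for the $\sigma_k$-Yamabe Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $2\le k<n/2$ we expand the $\Gamma_k$-Green function at each pole, for every order of vanishing of the Weyl tensor. When the first correction is a constant, this constant is strictly positive except on the round sphere with one pole. In the borderline case a $\sqrt{\log}$ law holds, and we locate the global coefficient at order $(\log)^{-1/2}$. The Green function is smooth near its poles whenever $n\le6k$. For every $k\ge3$ this bound is sharp: in each odd dimension $n>6k$ there is a Green function which is not $C^3$ in any punctured neighborhood of its pole.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Three things are known about the Green function of the conformal Laplacian near its pole. It is smooth, it has an expansion, and the constant in that expansion is positive when it is a mass. This paper examines all three for the Green functions of the $\sigma_k$-Yamabe problem.

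\subsection{The linear model}

Let $G_p$ be the Green function of the conformal Laplacian on a closed manifold of positive Yamabe type, and let $\rho$ be the radius in conformal normal coordinates at $p$. Lee and Parker \cite{LP} expand $G_p$ as $\rho^{2-n}$, followed by terms computed from the curvature at $p$, followed by a global constant. If the Weyl tensor vanishes to high enough order, the constant is a multiple of the ADM mass of $G_p^{4/(n-2)}g$. It then vanishes only for the round sphere.

\subsection{The \texorpdfstring{$\Gamma_k$}{Gamma-k}-Green function}

Throughout, $2\le k<n/2$, and $(M^n,g_0)$ is a smooth closed connected manifold whose Schouten tensor
\[
 A_{g_0}=\frac1{n-2}\Bigl(\Ric_{g_0}-\frac{R_{g_0}}{2(n-1)}g_0\Bigr)
\]
has eigenvalues in $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Let $S\subset M$ be finite and nonempty. Li and Nguyen \cite[Theorem~1.2]{LN} proved that there is a unique positive viscosity solution $v_0$ of
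\begin{equation}\label{eq:green}
 \lambda\bigl(A_{v_0^{4/(n-2)}g_0}\bigr)\in\partial\Gamma_k\ \text{ on }M\setminus S,
 \qquad \lim_{x\to q}\operatorname{dist}(x,q)^{n-2}v_0(x)=1\quad(q\in S),
\end{equation}
and that $v_0\in C^{1,1}_\loc(M\setminus S)$. In the introduction to \cite{LN} they ask whether the Green metric has a mass and whether that mass is positive. They note that positivity follows from \cite{LNB} when $M$ is locally conformally flat. They also ask whether $v_0$ is smooth in a punctured neighborhood of each pole, at least for $k=2$.

The closest work is that of Deng and Lu \cite{DL}, who obtained pointwise expansions for $k=2$. They found a constant term $A_p\ge0$ for $n\le7$ and a $\sqrt{\log}$ term for $n=8$. For $n>8$ they found a nonlinear equation on $\Sp$, the \emph{cell}, and when the Weyl tensor is nonzero at the pole they continued the expansion to the indicial root $n-6$. The preprint \cite{Cells} studies the cell and its indicial roots for $\Gamma_k$ in high dimensions, where the first correction has relative order two. Green functions were introduced with a view to compactness for the $\sigma_k$-Yamabe problem. That problem is the subject of the recent preprints \cite{DLW,Comp2,Compk,Noncomp}, which we do not use.

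\subsection{The two thresholds and the main results}

Fix $p\in S$. By Cao \cite{Cao} and G\"unther \cite{Gu}, there is a conformal metric $g=(1+O(\rho^2))g_0$ with $\det g\equiv1$ in $g$-normal coordinates $x=\rho\theta$ near $p$. Write the Green metric as $g_v=v^{4/(n-2)}g$, let $W$ be the Weyl tensor, and set
\[
 \alpha=\frac{n-2k}{k},\qquad U=v^{\frac{\alpha}{n-2}},\qquad
 j=2+(\text{order of vanishing of $W$ at $p$})\in\{2,3,\dots,\infty\}.
\]
Then $U\sim\rho^{-\alpha}$. A remainder written $O_\infty$ or $o_\infty$ is smooth for small $\rho>0$ and obeys the same bound after any number of derivatives $\rho\partial_\rho$ and $\nabla_\theta$. A quantity is \emph{local} if it depends only on a finite jet of $g$ at $p$.

\begin{theorem}\label{thm:main}
The following expansions hold as $\rho\to0$, with some $\eps>0$.
\begin{enumerate}
\item \textbf{The case $j>\alpha$, which includes every pole if $n<4k$.} One has
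\begin{equation}\label{eq:main1}
 U=\rho^{-\alpha}+A_p+O_\infty(\rho^\eps).
\end{equation}
If $M$ is conformal to the round sphere and $S=\{p\}$, then $A_p=0$. In all other cases $A_p>0$.

\item \textbf{The case $j=\alpha$.} Put $L=\log(1/\rho)$. There are local numbers $\Lambda_p>0$ and $\ell_p$, local smooth functions $\Psi_0,\Psi_1$, and a constant $A_p$ such that
\begin{equation}\label{eq:main2}
 U=\rho^{-\alpha}+\sqrt{\Lambda_pL}+\Psi_0(\theta)
 +\frac{\ell_p\log L+\Psi_1(\theta)+A_p}{\sqrt L}+o_\infty(L^{-1/2}).
\end{equation}
If $n=4k$, then
\begin{equation}\label{eq:Lambda}
 \Lambda_p=\frac{(k-1)\,|W(p)|^2}{(n-2)(n-1)n(n+2)}.
\end{equation}

\item \textbf{The case $j<\alpha$.} The cell equation \eqref{eq:cell} has a unique solution $\phi\in C^{1,1}(\Sp)$, and
\begin{equation}\label{eq:main3}
 U=\rho^{-\alpha}\Bigl(1+\frac\alpha2\rho^j\phi(\theta)+o(\rho^j)\Bigr).
\end{equation}
Suppose that the cell is nondegenerate, meaning that its Newton tensor is uniformly positive. This always holds if $j\le3$. Then there are local data $m\ge\alpha$, $\psi_*>0$, $\ell_p$, $\Phi_i$ and a constant $A_p$ such that
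\begin{equation}\label{eq:main4}
 U=\rho^{-\alpha}\Bigl[1+\sum_{j\le i\le m}\rho^i\Phi_i(\theta)
 +\rho^m\Bigl(\ell_p\log\frac1\rho+A_p\Bigr)\psi_*(\theta)+O_\infty(\rho^{m+\eps})\Bigr].
\end{equation}
The sum is over integers, and $\ell_p=0$ unless $m$ is an integer. For $k=2$ one has $m=n-4-j$. The expansion continues to all orders in powers of $\rho$ and $\log\rho$.
\end{enumerate}
\end{theorem}

If $n<4k$, then $\alpha<2$, so \eqref{eq:main1} also holds in the original metric $g_0$.

For $k=2$, Theorem~\ref{thm:main} strengthens \cite[Theorems~1.1 and~1.2]{DL}. The inequality $A_p\ge0$ becomes strict, with rigidity. The borderline expansion reaches the global coefficient, and its alternative without a $\sqrt{\log}$ term is shown not to occur. The case $W(p)=0\ne\nabla W(p)$ is expanded completely. All remainders except that in \eqref{eq:main3} may be differentiated. In view of \cite{DL,Cells}, we claim no novelty for the pointwise expansion in (iii) when $j=2$.

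In case (i) the end of $g_v$ has the form $(1+A_pr^{-\alpha})^{4/\alpha}\gE+O_\infty(r^{-\alpha-\eps})$, where $r=1/\rho$. Its $k$-mass in the sense of \cite{GWW,LNM} is therefore that of the generalized Schwarzschild metric, a positive multiple of $A_p^k$. So (i) is a positive mass theorem for the Green metric.

The next two theorems concern the smoothness question.

\begin{theorem}\label{thm:smooth}
If $n\le6k$, then $v$ is smooth in a punctured neighborhood of every pole. In any dimension, $v$ is smooth in a punctured neighborhood of $p$ if $j\le3$, if $j\ge\alpha$, or if the cell is nondegenerate. In all these cases $T_{k-1}(A_{g_v})$ is positive definite near $p$, unless $M$ is conformal to the round sphere and $S=\{p\}$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $k\ge2$ and $n>6k$. There is a smooth metric on $\mathbb S^n$, arbitrarily $C^2$-close to the round one, and a point $p$ such that the following hold for $S=\{p\}$.
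\begin{enumerate}
\item One has $j<\alpha$, and the cell is degenerate.
\item If $k\ge3$ and $n$ is odd, then $v$ is not $C^3$ in any punctured neighborhood of $p$.
\end{enumerate}
\end{theorem}

Thus for every $k\ge3$ the smoothness question has a negative answer, and the first dimension in which smoothness fails is exactly $6k+1$. For $k=2$ the answer is positive up to dimension $12$, and the nondegeneracy hypothesis mentioned in \cite[Theorem~1.2(a)]{DL} can fail in every higher dimension. We do not decide smoothness at degenerate cells when $k=2$ or when $n$ is even.

\subsection{Organization}

Section~\ref{sec:prelim} collects the tools. Sections~\ref{sec:mass}, \ref{sec:critical} and \ref{sec:cell} prove the three parts of Theorem~\ref{thm:main}, and Section~\ref{sec:cell} ends with the proof of Theorem~\ref{thm:smooth}. Section~\ref{sec:example} proves Theorem~\ref{thm:sharp}.

\section{The Green end and analytic preliminaries}\label{sec:prelim}

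\subsection{The cone and its defining function}

We regard $\Gamma_k$ as a convex cone of symmetric matrices. Write $X:Y=\tr(XY)$, and let $T_l=\partial\sigma_{l+1}/\partial X$ be the Newton tensors. Recall that $T_l\ge0$ on $\Gb$ for $l<k$, and that
\begin{equation}\label{eq:trace}
 |X|\le\tr X\qquad\text{on }\overline{\Gamma_2}\supset\Gb.
\end{equation}
Define
\[
 f(X)=\max\{t:X-tI\in\Gb\}.
\]
This function is Lipschitz, nondecreasing, positively homogeneous of degree one, and superadditive. Also $\Gamma_k=\{f>0\}$, $f(X+tI)=f(X)+t$ and $f(X)\le\frac1n\tr X$. For a unit vector $\theta$,
\begin{equation}\label{eq:rankone}
 f(\beta I-\tau\,\theta\otimes\theta)=\beta-\tfrac kn\tau\qquad(\tau\ge0).
\end{equation}
In particular $H:=\alpha\bigl(I-(\alpha+2)\theta\otimes\theta\bigr)=r^{\alpha+2}D^2(-r^{-\alpha})$ lies in $\partial\Gamma_k$.

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item Let $X\in\partial\Gamma_k$. Then $T_{k-1}(X)>0$ if and only if $X$ has a negative eigenvalue. In that case $f$ is smooth near $X$, $Df(X)=T_{k-1}(X)/\tr T_{k-1}(X)$, and $f(Y)\le Df(X):Y$ for all $Y$, with equality at $Y=X$.
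\item One has $f(H+E)=N_0:E-Q(E)+O(|E|^3)$, where
\begin{align*}
 N_0&=\frac kn\,\theta\otimes\theta+\frac{n-k}{n(n-1)}(I-\theta\otimes\theta),\\
 Q(E)&=\frac{k-1}{\alpha n(n-1)}\Bigl(\frac{n-k}{n-2}|E^\circ|^2+k|b|^2\Bigr).
\end{align*}
Here $b$ is the component of $E\theta$ orthogonal to $\theta$, and $E^\circ$ is the trace-free part of $E|_{\theta^\perp}$.
\item If $N_0:E=0$, and either $Q(E)=0$ or $E\in\Gb$, then $E\in\R H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\lambda$ be the eigenvalues, and let $\lambda|i$ omit the $i$th one. If $\sigma_{k-1}(\lambda|i)=0$, then also $\sigma_k(\lambda|i)=0$. When two consecutive coefficients of a real-rooted polynomial vanish, all lower ones vanish. So $\lambda$ has at most $k-1$ nonzero entries. Then $\sigma_l(\lambda)\ge0$ for every $l$, whence $X\ge0$. Conversely, a nonnegative $X\in\partial\Gamma_k$ has rank less than $k$, and $T_{k-1}(X)$ is singular. The other assertions follow from the implicit function theorem for $\sigma_k(X-tI)=0$, concavity and homogeneity.

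(ii) Symmetry, $\tr N_0=1$ and $N_0:H=0$ determine $N_0$. Since $T_{k-1}(H)(\theta,\theta)=\binom{n-1}{k-1}\alpha^{k-1}$, we get $\tr T_{k-1}(H)=\binom nk\alpha^{k-1}$. The form $Q$ depends only on $E$ modulo $I$ and $H$. So we may assume that $E$ consists of the blocks $b$ and $E^\circ$ alone. With $Y=\alpha I+E^\circ$ on $\theta^\perp$,
\begin{align*}
 \sigma_k(H+E)&=-\alpha(\alpha+1)\sigma_{k-1}(Y)+\sigma_k(Y)-T_{k-2}(Y)(b,b)\\
 &=-\alpha^{k-2}\Bigl[\frac1k\binom{n-3}{k-2}|E^\circ|^2+\binom{n-2}{k-2}|b|^2\Bigr]+O(|E|^3).
\end{align*}
Division by $\binom nk\alpha^{k-1}$ gives the formula.

(iii) If $Q(E)=0$, then $E\in\operatorname{span}(I,H)$, and $N_0:E=0$ removes $I$. If $E\in\Gb$, then $0\le f(H+tE)\le N_0:(H+tE)=0$ for $t\ge0$, so $Q(E)=0$.
\end{proof}

By \eqref{eq:rankone}, a radial function $P$ satisfies
\begin{equation}\label{eq:radial}
 f(D^2P)\le N_0:D^2P=\frac kn\Bigl(P''+\frac{\alpha+1}rP'\Bigr),
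 \qquad\text{with equality if }P''\le P'/r.
\end{equation}
In particular $f(D^2(-r^{-\gamma}))=\frac kn\gamma(\alpha-\gamma)r^{-\gamma-2}$ for $\gamma>0$.

\subsection{Inversion}

Put $y=x/|x|^2$, $r=|y|=1/\rho$ and $g_\infty=\rho^{-4}g$. Then $g_\infty=dr^2+r^2\gamma_r$, where the metrics $\gamma_r$ on $\Sp$ have the standard volume form. Thus $e=g_\infty-\gE$ satisfies $e\,y=0$ and $\tr e=O(|e|^2)$. A bar over a function denotes its mean on the sphere of radius $r$. We write tensors as matrices in the orthonormal frame $g_\infty^{-1/2}\partial_{y_a}$. A prime on a curvature tensor denotes its linearization at $\gE$.

\begin{lemma}\label{lem:background}
The tensor $g-\gE$ vanishes at $p$ to order exactly $j$. If $j<\infty$, then $e=O_\infty(r^{-j})$ and $A_{g_\infty}=\cC+O_\infty(r^{-j-3})$, where $\cC$ is smooth and homogeneous of degree $-j-2$ on $\R^n\setminus\{0\}$. Moreover:
\begin{enumerate}
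\item The means of $\tr A_{g_\infty}$ and $N_0:A_{g_\infty}$ are $O(r^{-2j-2})$. So $\tr\cC$ and $N_0:\cC$ have mean zero.
\item $\dv T_1(\cC)=0$ and $\cC(\theta,\theta)=-\tr\cC/(n-2)$. If $j\le3$, then $\tr\cC=0$.
\item If $j\le n-4$, then $\cC$ is not the Hessian of a distribution on $\R^n\setminus\{0\}$.
\end{enumerate}
\end{lemma}

If $j=\infty$, we replace $j$ by $n$ and $\cC$ by $0$ in all estimates.

\begin{proof}
The first assertion is known (see \cite{HV}), and we include the short proof. Let $h\ne0$ be the lowest Taylor term of $g-\gE$, of degree $d\ge2$. From $hx=0$ one computes $\Rm'(h)(\cdot,x,\cdot,x)=-\frac12d(d+1)h$. Since $\tr h=0$, this gives $\Ric'(h)(x,x)=0$. Suppose that $W'(h)=0$. Then the linearized Cotton tensor vanishes, so $A'(h)=D^2\varphi$ for a homogeneous polynomial $\varphi$ of degree $d$. Hence $(n-2)d(d-1)\varphi+|x|^2\Delta\varphi=0$. The eigenvalues of $|x|^2\Delta$ on such polynomials are nonnegative, so $\varphi=0$. Then $\Rm'(h)=0$ and $h=0$, a contradiction. Thus $W'(h)\ne0$ and $d=j$. Let $e_j$ be the leading term of $e$, which is the image of $h$ under inversion. Then $\cC=A'(e_j)$.

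The spheres have mean curvature exactly $(n-1)/r$, so the Riccati equation gives $\Ric_{g_\infty}(\partial_r,\partial_r)=O(r^{-2j-2})$. Also $R_{g_\infty}=\dv\dv e+O(r^{-2j-2})$ and $\theta\cdot\dv e=-\tr e/r$. By the divergence theorem, $\overline{R_{g_\infty}}=O(r^{-2j-2})$. This proves (i) and the formula for $\cC(\theta,\theta)$. The identity $\dv T_1(\cC)=0$ is the linearized Bianchi identity. Since $\Delta_g\rho^{2-n}=0$, we have $R_{g_\infty}=\rho^4R_g$, and $R_g=O(\rho^2)$ by \cite[Theorem~5.1]{LP}. This proves (ii).

If $\cC=D^2u$, then $e_j+2u\,\gE$ has zero linearized Ricci tensor. Its linearized curvature tensor is $W'(e_j)$, which is then divergence-free and harmonic by the Bianchi identities. It is homogeneous of degree $-j-2\in[2-n,0)$, so it equals a constant tensor times $r^{2-n}$. Being divergence-free, it vanishes. By conformal covariance $W'(h)=0$, a contradiction.
\end{proof}

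\subsection{The equation and the first barriers}

Write $g_v=e^{-2w}g_\infty$. Then $U=\rho^{-\alpha}e^{-\alpha w/2}$, $w\to0$ at infinity, and \eqref{eq:green} reads
\[
 f(\cA[w])=0,\qquad
 \cA[w]:=A_{g_\infty}+\nabla^2w+dw\otimes dw-\tfrac12|dw|^2g_\infty.
\]
This holds in the viscosity sense and almost everywhere. By \eqref{eq:rankone}, $\frac12|dw|^2g_\infty-dw\otimes dw\in\Gb$. Hence $w$ obeys a constraint which is affine in $w$:
\begin{equation}\label{eq:linear}
 A_{g_\infty}+\nabla^2w\in\Gb\quad\text{almost everywhere}.
\end{equation}
For smooth $P$, with $[P]=r|DP|+r^2|D^2P|\le1$, we have
\begin{equation}\label{eq:expand}
 r^2\cA[P]=r^2(D^2P+\cC)+O\bigl(r^{-j-1}+r^{-j}[P]+[P]^2\bigr).
\end{equation}

Let $P$ be smooth on $\{r\ge R\}$ and tend to zero. We call $P$ a \emph{lower barrier} if $f(\cA[P])>0$, and an \emph{upper barrier} if $f(\cA[P])<0$. A lower barrier with $P\le w$ on $\{r=R\}$ stays below $w$. Indeed, $\cA$ is unchanged by adding constants, so a positive maximum of $P-w$ would contradict the viscosity inequality. The symmetric statement holds for upper barriers.

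\begin{lemma}\label{lem:barrier}
Using only \eqref{eq:expand}, one has the following for large $r$.
\begin{enumerate}
\item $w\le Cr^{-\gamma}$ if $0<\gamma\le j$ and $\gamma<n-2$.
\item $w\ge-Cr^{-\gamma}$ if $0<\gamma\le j$ and $\gamma<\alpha$.
\item If $j>\alpha$, then $w\ge-Cr^{-\alpha}$.
\item If $j<\alpha$, $u=O_\infty(r^{-j})$ and $f(D^2u+\cC)\ge\kappa r^{-j-2}$ with $\kappa>0$, then $w\ge u-o(r^{-j})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q_\gamma=\eps(r/R)^{-\gamma}$. Choose first $\eps$ small, and then $R$ so large that $|w|\le\eps/4$ on $\{r=R\}$. If $\gamma\le j$, then $r^{-j}+q_\gamma^2\le(\eps+R^{-j}/\eps)q_\gamma$ on $\{r\ge R\}$, which is a small multiple of $q_\gamma$.

For (i), $r^2\Delta q_\gamma=-\gamma(n-2-\gamma)q_\gamma$, so $q_\gamma$ is an upper barrier. For (ii), \eqref{eq:radial} shows that $-q_\gamma$ is a lower barrier. For (iii), take $\alpha<\delta<\min\{j,2\alpha\}$ and $P=-q_\alpha+\vartheta q_\delta$ with $\vartheta=\frac{\alpha(\alpha+2)}{2\delta(\delta+2)}$. Then $P''\le P'/r$ and $r^2f(D^2P)=\frac kn\delta(\delta-\alpha)\vartheta q_\delta$. This dominates $r^{-j}+q_\alpha^2$, so $P$ is a lower barrier. For (iv), take $j<\gamma<\alpha$. By superadditivity, $r^2f(D^2(u-q_\gamma)+\cC)\ge\kappa r^{-j}+c\,q_\gamma$, which dominates the error in \eqref{eq:expand}. So $u-q_\gamma$ is a lower barrier. In each case the ordering on $\{r=R\}$ holds by construction.
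\end{proof}

\subsection{Blow-downs and regularity}

Local convergence always refers to $\R^n\setminus\{0\}$.

\begin{lemma}\label{lem:blowdown}
Let $0<\beta\le j$, and suppose that $w_R=R^\beta w(R\,\cdot)$ is bounded in $L^1_\loc$ as $R\to\infty$. Then every sequence $R\to\infty$ has a subsequence along which $w_R$ converges in $L^1_\loc$ to some $u$. In the sense of measures, $D^2u+\cC\in\Gb$ if $\beta=j$, and $D^2u\in\Gb$ if $\beta<j$. If $u\in C^{1,1}_\loc$, then $(w_R-u)_+\to0$ locally uniformly along the subsequence.
\end{lemma}

\begin{proof}
The rescaled metrics $g_R(y)=g_\infty(Ry)$ converge smoothly to $\gE$. The trace of \eqref{eq:linear} gives $\Delta_{g_R}w_R\ge-C$ locally. So these Laplacians are locally bounded as measures, and $w_R$ is bounded in $W^{1,1}_\loc$. The convex constraint \eqref{eq:linear} passes to distributional limits. Finally, the local maximum principle \cite[Theorem~9.20]{GT} gives
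$\sup_{B_t}(w_R-u)\le Ct^{-n}\|w_R-u\|_{L^1(B_{2t})}+Ct^2$ on small balls. Let $R\to\infty$ and then $t\to0$.
\end{proof}

We use Savin's small perturbation theorem \cite{Savin} in the following form. Suppose that $F(X,\xi,x)$ is nondecreasing in $X$, that $F(0,0,x)=0$, and that $F$ is $C^2$ and uniformly elliptic for $|X|+|\xi|\le\delta$. Then a viscosity solution of $F(D^2z,Dz,x)=0$ in $B_1$ with small sup norm satisfies $\|z\|_{C^{2,1/2}(B_{1/2})}\le\delta$. The required smallness depends only on $n$, $\delta$, the ellipticity constants and the $C^2$ bound for $F$.

\begin{lemma}\label{lem:regular}
Suppose that $\eps_R\to0$, that $R^{-j}/\eps_R\to\kappa\in\{0,1\}$, and that $w(R\,\cdot)/\eps_R$ converges locally uniformly to a smooth function $u$. Suppose that $D^2u+\kappa\cC$ lies in $\partial\Gamma_k$ and has a negative eigenvalue at every point. Then $w$ is smooth and $T_{k-1}(\cA[w])>0$ for large $r$, and the convergence holds in $C^\infty_\loc$.

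If $P(R\,\cdot)/\eps_R\to u$ in $C^\infty_\loc$ as well, then $z=w-P$ solves
\begin{equation}\label{eq:difference}
 a^{il}z_{il}+b^iz_i=-f(\cA[P]),
\end{equation}
where $a(R\,\cdot)\to Df(D^2u+\kappa\cC)$ and $Rb(R\,\cdot)\to0$ in $C^\infty_\loc$.
\end{lemma}

\begin{proof}
Rescale the equation and multiply it by $R^2/\eps_R$. This gives operators $F_R(X,\xi,y)$ which are nondecreasing in $X$. Near the $2$-jet of $u$ they converge smoothly to $f(X+\kappa\cC(y))$, which is smooth and elliptic there by Lemma~\ref{lem:cone}(i). Fix a ball $B\Subset\R^n\setminus\{0\}$. The linearized Dirichlet problem at $u$ on $B$ has no zeroth-order term, so it is invertible. The implicit function theorem gives solutions $u_R$ of $F_R=0$ in $B$ which tend to $u$ in $C^{2,1/2}(\overline B)$, and hence smoothly in the interior.

Apply Savin's theorem to $w(R\,\cdot)/\eps_R-u_R$, with the operator recentered at $u_R$. The difference tends to zero in $C^{2,1/2}$ on a smaller ball, and Schauder estimates give smooth convergence. Equation \eqref{eq:difference} follows by integrating the linearization along the segment from $P$ to $w$.
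\end{proof}

Thus the Harnack inequality and Schauder estimates apply to \eqref{eq:difference} on dyadic annuli, with uniform constants.

\subsection{Outline of the argument}

In each regime we first identify a uniform blow-down and then apply Lemma~\ref{lem:regular}. The cell, the corrected $\sqrt{\log}$ barriers, the comparison by rotations and the indicial analysis follow ideas of \cite{DL}. That paper fixes the amplitude of the blow-down through a quadratic Newton flux, which is special to $k=2$. We use instead the spherical mean of the linear inequality obtained by contracting \eqref{eq:linear} with $N_0$. This inequality is a lower bound for an intermediate Schouten curvature in the sense of \cite{LMQZ}. Its mean is almost monotone. It fixes the amplitude, and it also compares $A_p$ with the ADM mass.

\section{The case \texorpdfstring{$j>\alpha$}{j > alpha} and the positive mass}\label{sec:mass}

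\subsection{An almost monotone mean}

\begin{lemma}\label{lem:mean}
If $j\ge\alpha$, the limit $c=\lim_{r\to\infty}(-r^\alpha\bar w)\in(-\infty,\infty]$ exists. If $c=0$, then $\bar w\ge-Cr^{-2j}$.
\end{lemma}

\begin{proof}
Since $\gamma_r$ has the standard volume form, the mean of $\Delta_{g_\infty}w$ is exactly $\bar w''+\frac{n-1}r\bar w'$. Also $\nabla^2w(\partial_r,\partial_r)=w_{rr}$. Contract \eqref{eq:linear} with $N_0$ and average. By Lemma~\ref{lem:background}(i),
\[
 (r^{\alpha+1}\bar w')'\ge-Cr^{\alpha-2j-1}.
\]
The right side is integrable. So $r^{\alpha+1}\bar w'$ has a limit $\alpha c\in(-\infty,\infty]$, and $r^{\alpha+1}\bar w'\le\alpha c+Cr^{\alpha-2j}$. Integrate from infinity.
\end{proof}

For the rest of this section $j>\alpha$. By Lemma~\ref{lem:barrier},
\begin{equation}\label{eq:twosided}
 -Cr^{-\alpha}\le w\le o(r^{-\alpha}),\qquad\text{so}\quad0\le c<\infty.
\end{equation}

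\subsection{Strict positivity}

We need the positive mass theorem in the following form. A complete connected scalar-flat $n$-manifold with one end, on which the metric is $\gE+O_\infty(r^{-\nu})$ with $\nu>(n-2)/2$, has nonnegative ADM mass, and the mass is zero only for Euclidean space. This is due to Schoen and Yau for $n\le7$ \cite{SY79,Schoen} and to Witten for spin manifolds \cite{Witten}. For general $n$ see \cite{SY22} and \cite{BW}, together with the standard reduction and rigidity arguments of \cite{LP,Schoen}. We use it only at poles with $j>(n-2)/2$.

\begin{proposition}\label{prop:positive}
If $c=0$, then $M$ is conformal to the round sphere and $S=\{p\}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mean}, $\bar w\ge-Cr^{-2j}$.

\emph{Case 1: $j\le(n-2)/2$.} Since $j\ge2$, we have $n\ge6$ and $j\le n-4$. Lemma~\ref{lem:barrier}(i) gives $w\le Cr^{-j}$. With the lower bound on the mean, this makes $R^jw(R\,\cdot)$ bounded in $L^1_\loc$. A limit $u$ satisfies $D^2u+\cC\in\Gb$ and $0\le\bar u\le Cr^{-j}$.

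Since $\tr\cC$ has mean zero, $\bar u$ is subharmonic on $\R^n\setminus\{0\}$. Comparison with $\eps(1+r^{2-n})$ gives $\bar u=0$. So the nonnegative measure $\Delta u+\tr\cC$ has zero spherical means, and it vanishes. By \eqref{eq:trace}, $D^2u+\cC=0$. This contradicts Lemma~\ref{lem:background}(iii).

\emph{Case 2: $j>(n-2)/2$.} For $q\in S$, let $G_q>0$ be the Green function of the conformal Laplacian of $g$ which has the same leading singularity at $q$ as $v$. The Green metric has nonnegative scalar curvature, so the maximum principle gives $v\ge\sum_qG_q$, as noted in \cite{LN}. Put $F=\rho^{n-2}G_p$. Then $F\to1$ and $\Delta_{g_\infty}F=\frac{n-2}{4(n-1)}R_{g_\infty}F$.

Fix $\nu$ with $\frac{n-2}2<\nu<\min\{j,n-2\}$. Comparison with $\pm Cr^{-\nu}$ and Schauder estimates give $F=1+O_\infty(r^{-\nu})$. By Lemma~\ref{lem:background}(i), $(r^{n-1}\bar F')'=O(r^{n-3-2\nu})$, which is integrable. Hence
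\[
 r^{n-1}\bar F'\to-(n-2)\mathfrak m,\qquad \bar F=1+(\mathfrak m+o(1))r^{2-n}
\]
for some number $\mathfrak m$. The metric $h=G_p^{4/(n-2)}g=F^{4/(n-2)}g_\infty$ is complete and scalar-flat on $M\setminus\{p\}$. Since $e\,y=0$ and $\tr e=O_\infty(r^{-2j})$,
\[
 (\partial_bh_{ab}-\partial_ah_{bb})\theta^a=-\frac{4(n-1)}{n-2}\,\partial_rF+O(r^{-2\nu-1}).
\]
So the ADM mass of $h$ is a positive multiple of $\mathfrak m$, and $\mathfrak m\ge0$.

Put $\kappa=\sum_{q\ne p}G_q(p)\ge0$. Then $e^{-(n-2)w/2}=\rho^{n-2}v\ge F+(\kappa+o(1))r^{2-n}$. Take logarithms and average, noting that $(F-1)^2=o(r^{2-n})$. This gives
\[
 -Cr^{-2j}\le\bar w\le-\frac2{n-2}\bigl(\mathfrak m+\kappa+o(1)\bigr)r^{2-n}.
\]
As $2j>n-2$, we obtain $\mathfrak m=\kappa=0$. Thus $S=\{p\}$ and $h$ is Euclidean, so $M$ is conformal to the round sphere.
\end{proof}

In the exceptional case, uniqueness gives $v=G_p$. Then $w=O_\infty(r^{-\nu})$ with $\nu>(n-2)/2>\alpha$, and \eqref{eq:main1} holds with $A_p=0$. We assume from now on that $c>0$.

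\subsection{Uniform convergence of the blow-downs}

\begin{proposition}\label{prop:uniform}
One has $r^\alpha w\to-c$ uniformly in $\theta$.
\end{proposition}

\begin{proof}
By \eqref{eq:twosided}, Lemma~\ref{lem:blowdown} applies to $w_R=R^\alpha w(R\,\cdot)$. Any limit $u$ has $N_0:D^2u\ge0$ and $\bar u=-cr^{-\alpha}$. By \eqref{eq:radial} the measure $N_0:D^2u$ has zero means. Hence $N_0:D^2u=0$, and $u$ is smooth.

Let $c^*=\limsup_{|y|\to\infty}(-r^\alpha w)\in[c,\infty)$. We prove that $c^*=c$ by sliding paraboloids, as in \cite{Savin}. Choose $R_i\to\infty$ and unit vectors $y_i$ with $w_{R_i}(y_i)\to-c^*$ and $w_{R_i}\to u$. Put $z_i=w_{R_i}+c^*r^{-\alpha}$. Then $z_i\ge-o(1)$ locally uniformly, and $z_i(y_i)\to0$.

Fix a small $\eps>0$. For each $y'\in B_{1/8}(y_i)$, minimize $z_i+\frac\eps2|\cdot-y'|^2$ over $\overline{B_{1/2}(y_i)}$. For large $i$ the minimum points are interior. At such a point $y$ we have $z_i\le\eps$, $|Dz_i|\le\eps$ and $y'=y+Dz_i/\eps$. At almost all of them, $Y=D^2z_i+\eps I\ge0$ and the equation holds. For large $i$ it gives
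\[
 f\bigl(c^*r^{-\alpha-2}H+g_{R_i}^{-1/2}Yg_{R_i}^{-1/2}\bigr)\le C\eps.
\]
Because $c^*>0$, $N_0>0$ and $f$ is nondecreasing, the left side is at least $C^{-1}\min\{|Y|,1\}$. So $|Y|\le C\eps$.

The Lipschitz map $y\mapsto y+Dz_i/\eps$ therefore has Jacobian at most $C$ almost everywhere on the contact set, and it maps that set onto $B_{1/8}(y_i)$. Hence $\{z_i\le\eps\}\cap B_{1/2}(y_i)$ has measure at least $C^{-1}$. Let $i\to\infty$ and then $\eps\to0$. The nonnegative function $u+c^*r^{-\alpha}$, which is annihilated by $N_0:D^2$, must have a zero. By the strong maximum principle it vanishes identically. Taking means gives $c^*=c$.

Now every limit $u$ satisfies $u\ge-cr^{-\alpha}$ with equal means, so $u=-cr^{-\alpha}$. The last assertion of Lemma~\ref{lem:blowdown} supplies the upper bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}

Lemma~\ref{lem:regular} applies with $\eps_R=R^{-\alpha}$ and $\kappa=0$. It remains to obtain a rate. Fix $\alpha<\delta<\min\{j,2\alpha\}$. By \eqref{eq:radial} and \eqref{eq:expand}, for $a$ near $c$ and large $r$, the function $-ar^{-\alpha}+r^{-\delta}$ is a lower barrier and $-ar^{-\alpha}-r^{-\delta}$ is an upper barrier. Let $c_+(R)$ and $c_-(R)$ be the maximum and minimum of $-r^\alpha w$ on $\{r=R\}$. Put $\omega=c_+-c_-$ and $\eta=R^{\alpha-\delta}$. Comparison gives
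\begin{equation}\label{eq:trap}
 c_-(R)-\eta\le-r^\alpha w\le c_+(R)+\eta\qquad(r\ge R).
\end{equation}
With $a=c_+(R)+\eta$, the function $w+ar^{-\alpha}$ is nonnegative for $r\ge R$. It solves \eqref{eq:difference} with right side $O(r^{-\delta-2})$. The Harnack inequality on $\{r=2R\}$ and \eqref{eq:trap} give
\[
 \omega(2R)\le C\bigl(a-c_+(2R)\bigr)+C\eta\le C\bigl(\omega(R)-\omega(2R)\bigr)+C'\eta.
\]
Thus $\omega(2R)\le\frac C{C+1}\omega(R)+C'R^{\alpha-\delta}$, and $\omega(R)=O(R^{-\eps})$ for some $\eps>0$. By \eqref{eq:trap} and Schauder estimates, $w=-cr^{-\alpha}+O_\infty(r^{-\alpha-\eps})$. This is \eqref{eq:main1} with $A_p=\alpha c/2>0$. \qed

\section{The borderline case \texorpdfstring{$j=\alpha$}{j = alpha}}\label{sec:critical}

Here $j=\alpha\le(n-4)/2$, so Lemma~\ref{lem:background}(iii) applies.

\subsection{The amplitude is unbounded}

\begin{lemma}\label{lem:unbounded}
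There is no smooth $u$ on $\R^n\setminus\{0\}$ with $D^2u+\cC\in\R H$ at every point. Moreover, $-r^\alpha w\to+\infty$ uniformly in $\theta$.
\end{lemma}

\begin{proof}
Suppose that $D^2u+\cC=\lambda(y)D^2(-r^{-\alpha})$. The operator $\dv T_1$ annihilates $\cC$ and all Hessians, so $T_1(H)\nabla\lambda=0$. The eigenvalues of $T_1(H)$ are $\alpha(n-1)$ and $\alpha(n-3-\alpha)$, both positive. So $\lambda$ is constant and $\cC$ is a Hessian, which is impossible.

Suppose next that $c<\infty$ in Lemma~\ref{lem:mean}. Since $w\le Cr^{-\alpha}$, Lemma~\ref{lem:blowdown} gives a limit $u$ with $\bar u=-cr^{-\alpha}$ and $D^2u+\cC\in\Gb$. The nonnegative measure $N_0:(D^2u+\cC)$ has zero means, so it vanishes and $u$ is smooth. Lemma~\ref{lem:cone}(iii) now contradicts the first assertion. Hence $c=\infty$.

On $\{R/4<r<4R\}$, the function $C-R^\alpha w$ is nonnegative and its Laplacian is at most $CR^{-2}$. Its average on $\{R/2<r<2R\}$ tends to infinity. By the weak Harnack inequality \cite[Theorem~8.18]{GT}, so does its minimum on $\{r=R\}$.
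\end{proof}

\subsection{A family of barriers}

Put $s=\log r$ and $\cK[\varphi]=r^{\alpha+2}D^2(-r^{-\alpha}\varphi)$ for $\varphi=\varphi(s,\theta)$. In this section $\cC$ is evaluated on the unit sphere. We have $\cK[1]=H$ and
\begin{equation}\label{eq:cyl}
 N_0:\cK[\varphi]=\frac kn(\alpha\varphi_s-\varphi_{ss})-\frac{n-k}{n(n-1)}\Delta_\theta\varphi.
\end{equation}
Since $N_0:\cC$ has mean zero, there is a unique $\psi_0(\theta)$ of mean zero such that $B=\cC+\cK[\psi_0]$ satisfies $N_0:B=0$. By Lemmas~\ref{lem:cone}(iii) and \ref{lem:unbounded},
\begin{equation}\label{eq:F1}
 F_1:=\frac n{k\alpha}\,\overline{Q(B)}>0.
\end{equation}
Consider the profiles
\begin{equation}\label{eq:ansatz}
 P=-r^{-\alpha}\varphi,\qquad \varphi=a+\sum_{i=0}^3a^{-i}\psi_i(\theta),\qquad
 \frac{da}{ds}=\frac{F_1}a+\frac{F_2}{a^2}+\frac{F_3}{a^3}\pm\frac K{a^4}.
\end{equation}

\begin{lemma}\label{lem:family}
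There are local numbers $F_2,F_3$, local functions $\psi_1,\psi_2,\psi_3$ of mean zero, and constants $K,a_*,r_*$ with the following property. In the region $r\ge r_*$, $a_*\le a\le r^{1/8}$, the profile $P$ is a lower barrier for the sign $+$ and an upper barrier for the sign $-$. There, $f(\cA[P])=O_\infty(r^{-\alpha-2}a^{-4})$.
\end{lemma}

\begin{proof}
We have $\cK[\varphi]+\cC=aH+E$, where $E$ is a polynomial in $1/a$ with constant term $B$. Hence
\[
 f(aH+E)=a\,f(H+E/a)=N_0:E-a^{-1}Q(E)+\cdots
\]
is smooth in $(1/a,\theta)$, with constant term $N_0:B=0$. By \eqref{eq:cyl}, for $1\le i\le3$ the coefficient of $a^{-i}$ is
\[
 \frac{k\alpha}nF_i-\frac{n-k}{n(n-1)}\Delta_\theta\psi_i-G_i(\theta).
\]
Here $G_1=Q(B)$, and $G_i$ depends only on $\cC$ and on the $F_l,\psi_l$ with $l<i$. Choose $F_i$ to cancel the mean of $G_i$, which agrees with \eqref{eq:F1} for $i=1$. Then solve for $\psi_i$. The coefficient of $a^{-4}$ is $\pm\frac{k\alpha}nK-G_4(\theta)$, with $G_4$ independent of $K$. Fix $K$ so large that this has a strict sign, and then fix $a_*$ large. By \eqref{eq:expand},
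\[
 r^{\alpha+2}\cA[P]=aH+E+O(r^{-1}+a^2r^{-\alpha}).
\]
Since $\alpha\ge2$ and $a\le r^{1/8}$, the error is $O(r^{-1/2}a^{-4})$. The same expansions may be differentiated.
\end{proof}

For $a_*$ large, $0<da/ds\le a/8$, so the region in the lemma is preserved as $s$ increases. Integrating $ds/da$ gives $s=a^2/(2F_1)+c_1a+c_2\log a+\mathrm{const}+O(1/a)$, where $c_1,c_2$ depend only on $F_1,F_2,F_3$. On inverting, we find for either sign
\begin{equation}\label{eq:phib}
 \varphi=\sqrt{2F_1s}+b_0+\psi_0
 +\frac{b_1\log s+\psi_1/\sqrt{2F_1}+b}{\sqrt s}+o_\infty(s^{-1/2}).
\end{equation}
The numbers $b_0,b_1$ depend only on $F_1,F_2,F_3$. The number $b$ takes every real value as the solution $a$ is translated in $s$. Let $P_b$ be the profile with sign $+$ and parameter $b$. It is a lower barrier for large $r$.

\subsection{Proof of Theorem~\ref{thm:main}(ii)}

By Lemma~\ref{lem:barrier}(ii), $-r^\alpha w\le Cr^{1/10}$. So the lower barrier that starts with $a=R^{1/8}$ on a large sphere $\{r=R\}$ lies below $w$. By Lemma~\ref{lem:unbounded}, the upper barrier that starts with $a=a_*$ on a large sphere lies above $w$. With $\eta=r^{-\alpha}s^{-1/2}$, formula \eqref{eq:phib} gives $w=P_0+O(\eta)$. Hence Lemma~\ref{lem:regular} applies with $\eps_R=R^{-\alpha}\sqrt{2F_1\log R}$, $\kappa=0$ and $u=-r^{-\alpha}$.

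Note that $P_b=P_0-(b+o(1))\eta$. Let $b_*=\limsup_{|y|\to\infty}(P_0-w)/\eta$, which is finite. Then $w-P_{b_*}\ge-o(\eta)$. If $b<b_*$, every large sphere contains a point where $w<P_b$. Otherwise comparison would give $w\ge P_b$ near infinity, and so $b_*\le b$. Therefore
\[
 \min_{r=R}(w-P_{b_*})=o(\eta(R)).
\]
The difference $w-P_{b_*}$ solves \eqref{eq:difference} with right side $O_\infty(r^{-\alpha-2}s^{-2})$, which is $o(r^{-2}\eta)$. The Harnack inequality and Schauder estimates give $w-P_{b_*}=o_\infty(\eta)$. Substitution in $U=\rho^{-\alpha}e^{-\alpha w/2}$ proves \eqref{eq:main2}, with
\[
 A_p=\frac\alpha2b_*,\qquad \Lambda_p=\frac{n\alpha}{2k}\,\overline{Q(B)}>0.
\]

If $n=4k$, then $j=2$ and $\cC_{ab}=\pm\frac23W_{acbd}(p)\theta^c\theta^d$, the sign depending on the curvature convention; see \cite[Lemma~2.1]{DL}. This tensor is tangential and trace-free, so $\psi_0=0$ and $B=\cC$. The fourth moments of the sphere and $W_{acbd}W_{adbc}=\frac12|W|^2$ give $\overline{|\cC|^2}=\frac{2}{3n(n+2)}|W(p)|^2$. The formula for $Q$, with $n-k=3k$, now yields \eqref{eq:Lambda}. For $k=2$ it gives $|W(p)|^2/3360$, in agreement with \cite{DL}. \qed

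\section{The case \texorpdfstring{$j<\alpha$}{j < alpha}}\label{sec:cell}

The cell equation for $\phi$ on $\Sp$ is
\begin{equation}\label{eq:cell}
 \cS:=D^2\bigl(-r^{-j}\phi(\theta)\bigr)+\cC\in\partial\Gamma_k.
\end{equation}
The cell is \emph{nondegenerate} if $T_{k-1}(\cS)\ge\kappa I$ almost everywhere on the unit sphere, for some $\kappa>0$.

\subsection{The cell as a maximal subsolution}

\begin{proposition}\label{prop:cell}
Equation \eqref{eq:cell} has a unique solution $\phi\in C^{1,1}(\Sp)$, and $r^jw\to-\phi$ uniformly.
\end{proposition}

\begin{proof}
Let $\mathscr U$ be the set of functions $u=O(r^{-j})$ on $\R^n\setminus\{0\}$ with $D^2u+\cC\in\Gb$ in the sense of measures. By Lemma~\ref{lem:barrier}, $|w|\le Cr^{-j}$. So the functions $w_R=R^jw(R\,\cdot)$ have $L^1_\loc$ limits, and all of these lie in $\mathscr U$.

Given $u\in\mathscr U$, average the functions $t^ju(tOy)$ against a smooth probability density on $\R_+\times SO(n)$ supported within distance $\eps$ of the identity. The average is $O_\infty(r^{-j})$. It satisfies the same constraint, with $\cC$ changed by $O(\eps r^{-j-2})$. Since $j<\alpha$, we have $f(D^2(-r^{-j}))>0$. So after subtracting $C\eps r^{-j}$ we obtain a smooth $u^\eps$ with $f(D^2u^\eps+\cC)\ge\eps r^{-j-2}$. Also $u^\eps\to u$ in $L^1_\loc$. Lemma~\ref{lem:barrier}(iv), applied to each dilate of $u^\eps$, would give the same lower bound, so it is convenient to argue as follows. The set $\mathscr U$ is invariant under dilations $u\mapsto t^ju(t\,\cdot)$. The barrier in the proof of Lemma~\ref{lem:barrier}(iv) depends on $u^\eps$ only through its scale-invariant bounds, so it gives
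\[
 w(y)\ge t^{j}u^\eps(ty)-C_\eps r^{-\gamma}\qquad(r\ge R_\eps)
\]
for some $\gamma>j$, with constants independent of $t>0$. Taking $t=1/R$ and rescaling, we get
\begin{equation}\label{eq:lowercell}
 w_R\ge u^\eps-o(1)\quad\text{locally uniformly}.
\end{equation}
Hence every limit of $w_R$ dominates every element of $\mathscr U$. So there is only one limit $u$, and it is the largest element of $\mathscr U$. By dilation invariance, $u=-r^{-j}\phi(\theta)$.

Let $O_t$ be the rotation by angle $t$ in a coordinate plane. The average of the pullbacks of $\cC$ by $O_t$ and $O_{-t}$ is $\cC+O(t^2r^{-j-2})$. Hence
\[
 \tfrac12(u\circ O_t+u\circ O_{-t})-Ct^2r^{-j}\in\mathscr U,
\]
and this function is at most $u$. Divide by $t^2$, let $t\to0$, and sum over the coordinate planes. We obtain $-\Delta_\theta\phi\le C$, so $\tr\cS\le Cr^{-j-2}$. By \eqref{eq:trace}, $\phi\in C^{1,1}$.

Now $u^\eps\to u$ locally uniformly. So \eqref{eq:lowercell} and Lemma~\ref{lem:blowdown} give $w_R\to u$ locally uniformly. Stability of viscosity solutions gives \eqref{eq:cell}.

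If $u'=-r^{-j}\phi'$ is another $C^{1,1}$ solution, then $u'\in\mathscr U$, so $u'\le u$. If $t=\max r^j(u^\eps-u')$ were positive, the strict subsolution $u^\eps-tr^{-j}$ would touch $u'$ from below, which is impossible. Hence $u^\eps\le u'$, and $u=u'$.
\end{proof}

This proves \eqref{eq:main3}.

\begin{lemma}\label{lem:nondeg}
If $j\le3$, the cell is nondegenerate. Every nondegenerate cell is smooth.
\end{lemma}

\begin{proof}
If $j\le3$, then $\tr\cC=\cC(\theta,\theta)=0$. So $\tr\cS\ge0$ becomes $-\Delta_\theta\phi+j(n-2-j)\phi\ge0$, and either $\phi>0$ or $\phi\equiv0$. In the second case $\cC=0$ by \eqref{eq:trace}, contrary to Lemma~\ref{lem:background}(iii). Hence $\cS(\theta,\theta)=-j(j+1)\phi\le-\kappa<0$ on the unit sphere. Since $\cS$ is bounded there, Lemma~\ref{lem:cone}(i) gives nondegeneracy.

For a nondegenerate cell, let $\mathscr K$ be the essential range of $\cS$ on the unit sphere, and put $\tilde f(Y)=\min_{X\in\mathscr K}Df(X):Y$. This operator is concave and uniformly elliptic. By Lemma~\ref{lem:cone}(i), $\tilde f(D^2u+\cC)=0$ almost everywhere, and hence in the viscosity sense. The Evans--Krylov theorem and \cite[Theorem~8.1]{CC} give $u\in C^{2,\beta}_\loc$ for some $\beta>0$. Schauder theory for $f(D^2u+\cC)=0$ then gives smoothness.
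\end{proof}

\subsection{The first indicial root}

Assume now that the cell is nondegenerate. Put $N=Df(\cS)$ and $\cL=N:D^2$. Call $r^{-\mu}$ times a polynomial in $\log r$ with coefficients in $C^\infty(\Sp)$ a \emph{term of exponent} $\mu\in\mathbb C$.

\begin{lemma}\label{lem:root}
There are $m\ge\alpha$ and a smooth $\psi_*>0$ such that $\cL(r^{-m}\psi_*)=0$. Every term of exponent $\mu$ with $0<\operatorname{Re}\mu\le m$ that is annihilated by $\cL$ is a multiple of $r^{-m}\psi_*$. If $k=2$, then $m=n-4-j$.
\end{lemma}

\begin{proof}
For real $\mu$, the operator $\cL_\mu\psi=r^{\mu+2}\cL(-r^{-\mu}\psi)$ is elliptic on $\Sp$. Its principal eigenvalue is continuous in $\mu$. It lies between the extreme values of $\cL_\mu1=\mu\bigl(1-(\mu+2)N(\theta,\theta)\bigr)$. Now $\cL_\alpha1=N:H\ge f(H)=0$, while $\cL_\mu1<0$ for large $\mu$. This gives $m$ and $\psi_*$.

Put $\zeta=r^{-m}\psi_*$. By the maximum principle, every solution of $\cL z=0$ in $\{r\ge1\}$ that tends to zero is $O(\zeta)$. So a nonzero term as in the statement has $\operatorname{Re}\mu=m$ and no logarithm. Its real and imaginary parts, divided by $\zeta$, are periodic in $\log r$. They attain their maxima, so they are constant by the strong maximum principle.

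For $k=2$ we use the flux argument of \cite{DL}. The field $T_1(\cS)\nabla\zeta$ is divergence-free. Its flux through the closed hypersurface $\{\zeta=1\}$ is nonzero, because $T_1(\cS)>0$. Its flux through $\{r=R\}$ is a constant times $R^{n-4-j-m}$. Hence $m=n-4-j$.
\end{proof}

\subsection{Completion of the proofs of Theorems~\ref{thm:main} and \ref{thm:smooth}}

We use two standard facts on dilation-invariant elliptic operators \cite{Kon,KMR}. First, every term of exponent $\mu+2$ is the image under $\cL$ of a term of exponent $\mu$. Second, suppose that $z=O_\infty(r^{-a})$ and $\cL z=O_\infty(r^{-b-2})$, and let $a<b'<b$. Then, up to $O_\infty(r^{-b'})$, the function $z$ is a finite sum of terms annihilated by $\cL$ with $a\le\operatorname{Re}\mu\le b'$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
Lemma~\ref{lem:regular} applies with $\eps_R=R^{-j}$ and $\kappa=1$. The function $z=w+r^{-j}\phi$ solves \eqref{eq:difference} with right side $O_\infty(r^{-j-3})$. Choose $0<\eps<\min\{1,\alpha-j\}$. Since $\cL(-r^{-j-\eps})\ge f(D^2(-r^{-j-\eps}))>0$, comparison and Schauder estimates give $z=O_\infty(r^{-j-\eps})$.

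The metric $g_\infty$ is smooth in $(1/r,\theta)$. So the equation takes the form
\[
 \cL z=r^{-j-2}\,\Phi(r^{-1},\theta,Z),\qquad Z=(r^{j+1}Dz,\ r^{j+2}D^2z),
\]
where $\Phi$ is smooth and local, and $\Phi(0,\theta,Z)=O(|Z|^2)$. Suppose that $z$ is a finite sum of terms with $\operatorname{Re}\mu\ge j+\eps$, up to $O_\infty(r^{-a})$, where $a\ge j+\eps$. By Taylor's formula, $\cL z$ is a finite sum of terms up to $O_\infty(r^{-a-2-\eps/2})$. The two facts above then improve $a$ to $a+\eps/4$. By induction $z$ has a complete expansion.

Compare its terms in order of increasing $\operatorname{Re}\mu$. The forcing at exponent $\mu$ involves only the background and terms of smaller real part. By Lemma~\ref{lem:root}, $\cL_\mu$ is injective for $0<\mu<m$, and so invertible, since it has index zero. It follows inductively that the terms with $\operatorname{Re}\mu<m$ have integer exponents, contain no logarithm, and are local.

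On the line $\operatorname{Re}\mu=m$ there is no forcing unless $m$ is an integer. In that case the forcing is local and homogeneous. The cokernel of $\cL_m$ is one-dimensional. It is spanned by $r^{m+2}\cL(r^{-m}\psi_*\log r)$, because no solution of exponent $m$ contains a logarithm. Hence the term of exponent $m$ is $r^{-m}(\ell\psi_*\log r+\phi_m+b\psi_*)$. Here $\ell$ and $\phi_m$ are local once $\phi_m$ is normalized to have mean zero, and both vanish if $m$ is not an integer. Substitution in $U=\rho^{-\alpha}e^{-\alpha w/2}$ gives \eqref{eq:main4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Suppose that $j\ge\alpha$ or that the cell is nondegenerate. Apart from the round sphere with one pole, where $v=G_p$ is smooth, we have verified the hypotheses of Lemma~\ref{lem:regular} in each such case. Lemma~\ref{lem:nondeg} covers $j\le3$. If $n\le6k$, then $\alpha\le4$, so at every pole either $j\le3$ or $j\ge\alpha$.
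\end{proof}

\section{Loss of regularity for \texorpdfstring{$n>6k$}{n > 6k}}\label{sec:example}

Let $n>6k$, so that $\alpha>4$ and $n\ge13$. Write $y=(\xi,z)\in\R^{n-1}\times\R$ and $t=|\xi|$. We construct a symmetric metric whose Green metric has a Schouten tensor of rank one at a sequence of points on the axis $\{\xi=0\}$. For $k\ge3$, a $C^3$ solution would make certain components of the Cotton tensor vanish there. A small perturbation makes these components nonzero.

\subsection{An admissible deformation}

Put $e_0=2t^4r^{-8}(dt^2+dz^2)$ and $\cC=A'(e_0)$. Both are smooth on $\R^n\setminus\{0\}$.

\begin{lemma}\label{lem:example}
One has $f(\cC)\ge\kappa\,t^2r^{-8}$ for some $\kappa>0$.
\end{lemma}

\begin{proof}
Let $a=t^4r^{-8}$, and linearize the warped product $e^{2a}(dt^2+dz^2)+t^2g_{\mathbb S^{n-2}}$. The linearized Ricci tensor is $2(n-3)a/t^2$ times the identity in the sphere directions. In the $(t,z)$-plane it is
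\[
 -(a_{tt}+a_{zz})I+\frac{n-2}t\bigl(da\otimes dt+dt\otimes da-a_tI\bigr).
\]
The last bracket has eigenvalues $\pm|da|$. Here $|da|=4a/t$ and $a_{tt}+a_{zz}=12a/t^2$. So the Ricci eigenvalues are $t^2r^{-8}$ times $-12\pm4(n-2)$ and $2(n-3)$, the last with multiplicity $n-2$. With $\beta=10/(n-2)$, the eigenvalues of $\cC$ are therefore
\[
 t^2r^{-8}\Bigl[\lambda+\frac\beta{n-1}(1,\dots,1)\Bigr],\qquad
 \lambda=(3-\beta,\,-5-\beta,\,1,\dots,1).
\]
It suffices to show that $\lambda\in\Gamma_k$. We have
\[
 \frac{\sigma_l(\lambda)}{\binom{n-1}{l-1}}
 =\frac nl-4-2\beta-\frac{l-1}{n-1}(2-\beta)(6+\beta).
\]
The right side decreases in the real variable $l$. At $l=(n-1)/6\ge k$ it equals
\[
 \frac{28-22\beta-5\beta^2}{6(n-1)},
\]
which is positive because $\beta\le10/11$.
\end{proof}

\subsection{The symmetry group and the metric}

We choose a compact group $G\subset O(n-1)$ and a $G$-invariant symmetric tensor $\tau=\tau_{abc}\xi^c\,d\xi^ad\xi^b$. The group will have no nonzero invariant vector, and only scalar invariant symmetric forms. If $k=2$ or $n$ is even, take $G=O(n-1)$ and $\tau=0$.

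Otherwise write $\R^{n-1}=\mathbb C^l$, with coordinates $\zeta_i$ indexed by $i\in\mathbb Z/l$. Let $G$ be generated by the cyclic shift and by the map $\zeta_i\mapsto\omega^{2^i}\zeta_i$, where $\omega$ is a primitive $(2^l-1)$th root of unity. Since $l\ge3$, the $2l$ characters $\omega^{\pm2^i}$ are distinct and nontrivial. So there is no invariant vector. An invariant quadratic form equals $\sum c_i|\zeta_i|^2$, and the shift makes the $c_i$ equal. Put
\[
 \tau=\operatorname{Re}\sum_i\bigl(\bar\zeta_{i+1}\,d\zeta_i^2-\zeta_i\,d\zeta_i\,d\bar\zeta_{i+1}\bigr).
\]
This tensor is nonzero and $G$-invariant. The traces of $\tau_{abc}$ are invariant vectors, so they vanish. Also $\tau_{abc}\xi^a\xi^b\xi^c=0$, that is, $\tau_{abc}+\tau_{bca}+\tau_{cab}=0$. In particular $\tau_{abc}$ is not totally symmetric, so
\begin{equation}\label{eq:mixed}
 \tau_{abc}-\tau_{cba}\not\equiv0.
\end{equation}

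Let $\chi$ be a smooth function which vanishes on $[0,1]$ and equals one on $[2,\infty)$. Set
\[
 g_\infty=\gE+\chi(r/R_1)\bigl(e_0+r^{-6}\tau\bigr),\qquad g_0=\frac4{(1+r^2)^2}\,g_\infty.
\]
In the chart $x=y/r^2$, the tensors $\rho^4e_0$ and $\rho^4r^{-6}\tau$ have polynomial components of degrees $4$ and $5$. Indeed, the first is $2t^4(dt^2+dz^2)$ in the new variables. The second is $J\tau(x)J$ with $J=|x|^2I-2x\otimes x$.

So $g_0$ is a smooth $G$-invariant metric on $\mathbb S^n=\R^n\cup\{p\}$. It tends to the round metric in $C^2$ as $R_1\to\infty$. Fix $R_1$ large, so that $A_{g_0}>0$. Up to a constant factor, the Green metric with pole $p$ is $e^{-2w}g_\infty$ with $w\to0$. By uniqueness, $w$ is $G$-invariant. The present gauge is not conformal normal. However, \eqref{eq:expand} holds with $j=4$ and the present $\cC$, so Lemma~\ref{lem:barrier} applies.

\subsection{Points of rank one}

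\begin{lemma}\label{lem:rankone}
Suppose that $w$ is $C^2$ for large $r$. Then there are points $(0,z_i)$ with $z_i\to\infty$ at which $|\nabla w|=O(z_i^{-5})$ and $\cA[w]$ is a positive multiple of $dz\otimes dz$.
\end{lemma}

\begin{proof}
On the axis, the Hessian of $u_1=r^{-4}+3t^2r^{-6}$ is $r^{-6}\operatorname{diag}(2,\dots,2,20)$. So it is positive definite in a cone around the axis. Outside that cone, Lemma~\ref{lem:example} gives $f(\cC)\ge\kappa'r^{-6}$. Hence $f(\cC+\eta D^2u_1)\ge\kappa''r^{-6}$ everywhere, for small $\eta>0$. By Lemma~\ref{lem:barrier}(i) and (iv),
\[
 \phi_0:=\liminf_{z\to\infty}z^4w(0,z)\in(0,\infty).
\]
Choose $R_i\to\infty$ realizing this limit, and put $\varphi_i=\phi_0\bigl(z^{-4}-R_i^{-6}(z-R_i)^2\bigr)$. On $[R_i/2,2R_i]$ we have $w-\varphi_i\ge\phi_0R_i^{-6}(z-R_i)^2-o(R_i^{-4})$. At $R_i$ the difference is $o(R_i^{-4})$. So it has an interior minimum at some $z_i=(1+o(1))R_i$. There
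\[
 w_z=O(z_i^{-5}),\qquad w_{zz}\ge(18\phi_0+o(1))z_i^{-6}.
\]
By symmetry, $\nabla w$ is tangent to the axis, which is a unit-speed geodesic of $g_\infty$. Since $e_0=O(t^4)$, the curvature of $g_\infty$ on the axis is $O(z^{-7})$. Thus $\cA[w]_{zz}=w_{zz}+\frac12w_z^2+O(z_i^{-7})>0$.

By $G$-invariance, $\cA[w]=\operatorname{diag}(b,\dots,b,a)$ at $(0,z_i)$, and we have shown that $a>0$. The inequality $T_1(\cA[w])\ge0$ gives $b\ge0$. If $b$ were positive, $\cA[w]$ would lie in $\Gamma_k$. So $b=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

(i) Suppose that $j\ge\alpha$ or that the cell is nondegenerate. By Theorem~\ref{thm:smooth}, $w$ is smooth for large $r$, and there either $T_{k-1}(\cA[w])>0$ or the Green metric is flat. Both alternatives contradict Lemma~\ref{lem:rankone}, in view of Lemma~\ref{lem:cone}(i).

(ii) Let $k\ge3$ and $n$ be odd, and suppose that $w$ is $C^3$ for large $r$. Then the Schouten tensor $\hat A$ of $\hat g=e^{-2w}g_\infty$ is $C^1$. Take any curve through $(0,z_i)$, and parallel transport $\partial_z$ along it to a field $V$. Let $X$ be the restriction of $\hat A$ to $V^\perp$, written in a parallel frame. For $|V|=1$ we have $\sigma_l(X)=T_l(\hat A)(V,V)\ge0$ for $l=1,2$, because $k\ge3$. So $|X|\le\tr X$ along the curve. At $(0,z_i)$, $X=0$ by Lemma~\ref{lem:rankone}. There the function $\tr X\ge0$ has a minimum, so its derivative vanishes. Hence the derivative of $X$ vanishes as well. It follows that the Cotton tensor of $\hat g$ satisfies
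\begin{equation}\label{eq:cottonzero}
 \hat\nabla_c\hat A_{ab}-\hat\nabla_a\hat A_{cb}=0\quad\text{at }(0,z_i),
 \qquad\text{for all $\xi$-directions }a,b,c.
\end{equation}

We now compute the same components from the conformal class. The tensor $e_0$ has zero $3$-jet on the axis, so it does not contribute. Let $e_1=\vartheta(r)\tau$ with $\vartheta=r^{-6}$. The identities for $\tau_{abc}$ give
\[
 \tr e_1=0,\qquad(\dv e_1)_b=\frac{\vartheta'}r\tau_{abc}\xi^a\xi^c,\qquad
 \dv\dv e_1=0,\qquad\Delta e_1=\Bigl(\vartheta''+\frac{n+1}r\vartheta'\Bigr)\tau.
\]
The cyclic identity gives $\partial_a(\dv e_1)_b+\partial_b(\dv e_1)_a=r^{-1}\vartheta'\tau_{abc}\xi^c+O(t^3)$. Hence $R'(e_1)=0$ and
\[
 2\Ric'(e_1)_{ab}=-\Bigl(\vartheta''+\frac nr\vartheta'\Bigr)\tau_{abc}\xi^c+O(t^3)
 =6(n-7)r^{-8}\tau_{abc}\xi^c+O(t^3).
\]
The terms of the Cotton tensor of $g_\infty$ that are nonlinear in $e_1$ are $O(r^{-13})$. The Cotton tensors of $\hat g$ and $g_\infty$ differ by a contraction of the Weyl tensor with $\nabla w$. At $(0,z_i)$ this contraction is $O(z_i^{-7}\cdot z_i^{-5})$. Therefore the left side of \eqref{eq:cottonzero} equals
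\[
 \frac{3(n-7)}{n-2}\,z_i^{-8}\,(\tau_{abc}-\tau_{cba})+O(z_i^{-12}).
\]
By \eqref{eq:mixed}, some component is nonzero for all large $i$. This contradicts \eqref{eq:cottonzero}. \qed

\begin{thebibliography}{99}

\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.

\bibitem{Cao} J. Cao, \emph{The existence of generalized isothermal coordinates for higher-dimensional Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{324} (1991), 901--920.

\bibitem{DL} B. Deng and H. Lu, \emph{Green function asymptotics for the $\sigma_2$-Yamabe problem}, arXiv:2608.17403.

\bibitem{DLW} B. Deng, H. Lu and J. Wei, \emph{Blow-up phenomena for the $\sigma_2$-Yamabe equation}, arXiv:2607.11067.

\bibitem{GWW} Y. Ge, G. Wang and J. Wu, \emph{A new mass for asymptotically flat manifolds}, Adv. Math. \textbf{266} (2014), 84--119.

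\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Gu} M. G\"unther, \emph{Conformal normal coordinates}, Ann. Global Anal. Geom. \textbf{11} (1993), 173--184.

\bibitem{HV} E. Hebey and M. Vaugon, \emph{Le probl\`eme de Yamabe \'equivariant}, Bull. Sci. Math. \textbf{117} (1993), 241--286.

\bibitem{Kon} V. A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. \textbf{16} (1967), 209--292.

\bibitem{KMR} V. Kozlov, V. Maz'ya and J. Rossmann, \emph{Elliptic Boundary Value Problems in Domains with Point Singularities}, Amer. Math. Soc., 1997.

\bibitem{LP} J. M. Lee and T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. \textbf{17} (1987), 37--91.

\bibitem{LNM} Y. Y. Li and L. Nguyen, \emph{A generalized mass involving higher order symmetric functions of the curvature tensor}, Ann. Henri Poincar\'e \textbf{14} (2013), 1733--1746.

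\bibitem{LNB} Y. Y. Li and L. Nguyen, \emph{Harnack inequalities and B\^ocher-type theorems for conformally invariant, fully nonlinear degenerate elliptic equations}, Comm. Pure Appl. Math. \textbf{67} (2014), 1843--1876.

\bibitem{LN} Y. Y. Li and L. Nguyen, \emph{Existence and uniqueness of Green's functions to nonlinear Yamabe problems}, Comm. Pure Appl. Math. \textbf{76} (2023); arXiv:2001.00993.

\bibitem{LMQZ} H. Liu, S. Ma, J. Qing and S. Zhong, \emph{$p$-Laplace equations in conformal geometry}, preprint, 2023.

\bibitem{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{Schoen} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. \textbf{1365}, Springer, 1989, 120--154.

\bibitem{SY79} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979), 45--76.

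\bibitem{SY22} R. Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surveys in Differential Geometry \textbf{24}, International Press, 2022, 441--480.

\bibitem{Witten} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\bibitem{Cells} \emph{Nonlinear spherical cells and indicial structure for high-dimensional degenerate $\sigma_k$-Yamabe Green ends}, arXiv:2612.22159.

\bibitem{Comp2} \emph{Compactness for the $\sigma_2$-Yamabe problem in dimensions $5\le n\le26$}, arXiv:2612.38872.

\bibitem{Compk} \emph{Existence and optimal compactness for the $\sigma_k$-Yamabe problem}, arXiv:2612.29144.

\bibitem{Noncomp} \emph{Noncompactness for the $\sigma_k$-Yamabe problem}, arXiv:2612.29985.

\end{thebibliography}

\end{document}
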